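\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\n}[1]{\left\|#1\right\|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title[Euclidean distortion in ideals and lattices]{Euclidean distortion of finite subsets of unitarily invariant ideals and Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
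Every $n$-point metric space embeds into a Hilbert space with distortion $O(\log n)$, and for subsets of $L_p$ with $p<\infty$ the bound drops to $(\log n)^{1/2+o(1)}$.

We prove that the largest Euclidean distortion of an $n$-point subset of the trace class is $(\log n)^{1/2+o(1)}$. More generally, for $2\le q<\infty$ the distortion is $O((\log n)^{1-1/q}(\log\log n)^2)$ in every $q$-concave Banach lattice, and in every unitarily invariant ideal with a $q$-concave sequence space. The exponent $1-1/q$ is optimal for each $q$. It follows that a lattice or an ideal has nontrivial Euclidean distortion growth if and only if it has finite cotype. The embeddings are built from two generalized Mazur maps, given by $p$-convexification and by entropy minimization, with a heat flow inserted between them.
\end{abstract}

\maketitle

\section{Introduction}

One way to compare a Banach space $X$ with a Hilbert space, using nothing but distances, is to look at its finite subsets. Write $c_2^n(X)$ for the least $D$ such that every subset of $X$ with at most $n$ points embeds into a Hilbert space with bi-Lipschitz distortion at most $D$.
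This sequence is bounded when $X$ is isomorphic to a Hilbert space. It never grows faster than $\log n$ \cite{Bou}, and it does grow that fast when $X$ contains $\ell_\infty^m$'s uniformly \cite{LLR,AR}.
In between lies the rate $\sqrt{\log n}$, which Johnson and Lindenstrauss \cite{JL} asked about as a nonlinear counterpart of John's theorem.
For $L_1$ this rate was obtained up to a factor $\log\log n$ by Arora, Lee and Naor \cite{ALN}, building on \cite{ARV}, and the extra factor was removed by Chang, Naor and Ren \cite{CNR}.
Naor and Ren \cite{NR} say that $X$ has \emph{nontrivial Euclidean distortion growth} if $c_2^n(X)=o(\log n)$. They recently settled the old problem of whether $L_p$ has this property for all $2<p<\infty$, with the bound $O(p^3\sqrt{\log n}\log\log n)$.
Our purpose is to settle the same problem for all Banach lattices and all unitarily invariant ideals, with the optimal exponent in terms of concavity.

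The basic test case is the trace class $S_1$, for which we know of no earlier bound better than $O(\log n)$.
The arguments for $L_1$ start from the fact that the square root of its metric is Hilbertian, whereas $S_1$ does not even embed uniformly into a Hilbert space (see \cite{AMM} and \cite[Chap. 8]{BL}).
The argument of \cite{NR} uses the Mazur map from $L_p$ to $L_2$, which is Lipschitz on balls when $p>2$. The corresponding map on $S_1$ is only $\frac12$-H\"older \cite{Ric}.
We will show that nevertheless
\[
c\sqrt{\log n}\le c_2^n(S_1)\le C\sqrt{\log n}\,(\log\log n)^2 .
\]

Our tools come from the uniform classification of spheres. Odell and Schlumprecht \cite{OS} map the sphere of an unconditional space of finite cotype onto a Hilbert sphere in two steps, a $p$-convexification followed by an entropy minimization.
Ch\'avez-Dom\'inguez \cite{CD} studied both steps for unitarily invariant ideals. He proved that the first is a uniform homeomorphism when $p\ge3$, and that the second is one on positive parts of spheres.
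Mazur maps have often been used to transfer inequalities from Hilbert space, as in \cite{Mat,Oza,LWZ}.
What we add is a use for the space \emph{between} the two steps. In that space we split a function into frequency bands by means of a Markov semigroup, and then we apply the entropy map to each band separately. The semigroup is linear and preserves positivity, so the entropy map is only ever needed on positive matrices.

In Section \ref{sec-convexification} we estimate the $p$-convexification map with constants that stay bounded as $p\to1$. This allows $p-1$ to be as small as $1/\log\log n$.
In Section \ref{sec-entropy} we prove a two-sided estimate for the entropy map, and deduce that its energy along the heat flow is integrable with a dimension-free bound.
Section \ref{sec-scale} combines the two maps into an embedding that works at one scale of distances.
Section \ref{sec-lower} goes in the opposite direction: using the lifted codes of Guo, Kopparty and Sudan \cite{GKS}, we find $n$-point subsets of $\ell_q(\ell_1)$ that require distortion $(\log n)^{1-1/q-o(1)}$. Thus finite cotype does not give the rate $\sqrt{\log n}$, even for lattices.

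The main result is in Section \ref{sec-main}. If $2\le q<\infty$ and $X$ is a $q$-concave lattice, or an ideal $S_E$ with $E$ being $q$-concave, then
\[
c_2^n(X)=O\big((\log n)^{1-1/q}(\log\log n)^2\big),
\]
and in neither class can the exponent $1-1/q$ be lowered. We conclude that for these two families, containing $\ell_\infty^m$'s uniformly is the only obstruction to nontrivial Euclidean distortion growth.

\section{Notation and preliminaries}\label{sec-preliminaries}

Logarithms are natural, balls are closed, and $p'$ is the exponent conjugate to $p$. The Schatten $r$-norm of a matrix is $\n{\cdot}_r$, and $\re z=(z+z^*)/2$. The letter $H$ stands for a real Hilbert space, which may change from one occurrence to the next. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on the concavity exponent $q$.

\subsection{Concavity}
A Banach lattice is \emph{$q$-concave} if there is a constant $M$ such that $(\sum\n{x_j}^q)^{1/q}\le M\|(\sum|x_j|^q)^{1/q}\|$ for all finite families $(x_j)$. The best constant is denoted by $M_{(q)}$. Having $M_{(q)}=1$ means that $u\mapsto\|u^{1/q}\|^q$ is concave on the positive cone.
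A $q$-concave lattice has an $M_{(q)}$-equivalent lattice norm which is $q$-concave with constant $1$, and this renorming preserves $1$-symmetry \cite[Prop. 1.d.8 and its proof]{LT}.
A lattice that does not contain $\ell_\infty^m$'s uniformly is $q$-concave for some $2\le q<\infty$ \cite[Sec. 1.f]{LT}.

\subsection{Ideals and matrix norms}
For a space $E$ with a $1$-symmetric basis, the \emph{unitarily invariant ideal} $S_E$ consists of the compact operators on $\ell_2$ whose singular values form an element of $E$, and it is normed accordingly.
We will treat ideals and lattices together through the following two finite-dimensional settings.
\begin{enumerate}
\item[(S)] $\cA$ is the algebra of complex $m\times m$ matrices and $E$ is a $1$-symmetric norm on $\R^m$. The vector $s(a)$ lists the singular values of $a$ in decreasing order, and $u\prec v$ means $\sum_{j\le l}u_j\le\sum_{j\le l}v_j$ for every $l$.
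\item[(D)] $\cA$ is the algebra of diagonal matrices and $E$ is a $1$-unconditional norm on $\R^m$. Here $s(a)=(|a_{jj}|)_{j=1}^m$, and $u\prec v$ means $u_j\le v_j$ for every $j$.
\end{enumerate}
In both settings we have
\begin{equation}\label{eq-major}
s(a+b)\prec s(a)+s(b),\qquad s(ab)\prec s(a)s(b),
\end{equation}
as well as $s(a^*)=s(a)$ and $s_j(abc)\le\n{a}_\infty s_j(b)\n{c}_\infty$. Moreover, $s(a)\prec v$ with $v\ge0$ implies $\n{s(a)}_E\le\n{v}_E$. For (S) these facts are in \cite[Chap. IV]{Bha}, and for (D) they are obvious.

The \emph{$p$-convexification} of $E$ has norm $\n{u}_{E^{(p)}}=\n{|u|^p}_E^{1/p}$. For $a\in\cA$ we put
\[
\n{a}_X=\n{s(a)}_E,\qquad \n{a}_Y=\n{s(a)}_{E^{(p)}}.
\]
In Sections \ref{sec-convexification} to \ref{sec-scale}, $X$ and $Y$ denote the self-adjoint part of $\cA$ with these two norms, and we assume that
\[
2\le q<\infty,\qquad M_{(q)}(E)=1,\qquad 1<p\le\tfrac32,\qquad r=pq .
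\]

\subsection{Markov semigroups}\label{sub-markov}
Let $V$ be a finite set with weights $c_{xy}=c_{yx}>0$ for $x\ne y$, and let $\mu$ be a probability measure on $V$ with full support. The operator $LF(x)=\mu(x)^{-1}\sum_yc_{xy}(F(x)-F(y))$ acts on vector-valued functions and satisfies
\begin{equation}\label{eq-parts}
\sum_x\mu(x)\langle LF(x),F'(x)\rangle=\sum_{\{x,y\}}c_{xy}\langle F(x)-F(y),F'(x)-F'(y)\rangle .
\end{equation}
The \emph{energy} of $g:V\to H$ is $\cE(g)=\sum_{\{x,y\}}c_{xy}\n{g(x)-g(y)}^2$. The heat semigroup and its resolvents are
\[
P_t=e^{-tL},\qquad Q_t=(I+tL)^{-1}=\int_0^\infty P_\tau\,e^{-\tau/t}\,\frac{d\tau}{t}.
\]
For $t>0$ these are stochastic matrices with positive entries, reversible with respect to $\mu$.

\section{The $p$-convexification map for $p$ close to $1$}\label{sec-convexification}

Define $T:X\to Y$ by $T(x)=\operatorname{sign}(x)|x|^{1/p}$, so that $\n{T(x)}_Y^p=\n{x}_X$. This is the inverse of the map $G_p$ of \cite[Sec. 4]{CD}. For a fixed $p$, estimates of the following kind can be found in \cite{Ric,HSZ,CD}. We give direct proofs because we need the constants to be independent of $p$. For $|\gamma|<1$ set $A_\gamma=\int_0^\infty t^\gamma(1+t^2)^{-1}\,dt$.

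\begin{lemma}\label{lem-holder}
For $x,y\in X$ we have $\n{T(x)-T(y)}_Y\le4\n{x-y}_X^{1/p}$.
\end{lemma}

\begin{proof}
Let $\theta=1/p\in[\frac23,1)$, and note that $A_\theta\ge\frac1{2(1-\theta)}$. Evaluating on eigenvalues shows that
\[
A_\theta\,T(x)=\int_0^\infty t^\theta\re\big((x+it)^{-1}\big)\,dt .
\]
The matrix $D_t=(x+it)^{-1}-(y+it)^{-1}=(x+it)^{-1}(y-x)(y+it)^{-1}$ satisfies $s_j(D_t)\le\min\{2/t,s_j(x-y)/t^2\}$. For $\lambda\ge0$, splitting the integral at $t=\lambda$ gives
\[
\int_0^\infty t^\theta\min\Big\{\frac2t,\frac{\lambda}{t^2}\Big\}\,dt\le\Big(\frac2\theta+\frac1{1-\theta}\Big)\lambda^\theta\le\frac{2\lambda^\theta}{1-\theta}\le4A_\theta\lambda^\theta .
\]
By \eqref{eq-major}, $s(T(x)-T(y))\prec4s(x-y)^\theta$. Now take the norm of $E^{(p)}$.
\end{proof}

\begin{lemma}\label{lem-lipschitz}
If $x,y\in X$ have norm at most $R$, then
\[
\n{x-y}_X\le8R^{1/p'}\n{T(x)-T(y)}_Y .
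\]
\end{lemma}

\begin{proof}
Let $a=T(x)$, $b=T(y)$ and $\varepsilon=p-1\le\frac12$, so that $A_{\varepsilon-1}\ge\frac1{2\varepsilon}$. With $w_a=a(a+it)^{-1}$ we have
\[
A_{\varepsilon-1}\,x=\int_0^\infty t^{\varepsilon-1}\re(aw_a)\,dt,
\]
and likewise for $y$. The relations $(I-w_a)a=itw_a$ and $(b+it)w_b=b$ give
\[
aw_a-bw_b=w_a(a-b)+(I-w_a)(a-b)w_b .
\]
Here $\n{I-w_a}_\infty\le1$ and $s_j(w_a)\le\min\{1,s_j(a)/t\}$. Since
\[
\int_0^\infty t^{\varepsilon-1}\min\{1,\lambda/t\}\,dt=\Big(\frac1\varepsilon+\frac1{1-\varepsilon}\Big)\lambda^\varepsilon\le4A_{\varepsilon-1}\lambda^\varepsilon,
\]
we get $s(x-y)\prec4s(a-b)\big(s(a)^\varepsilon+s(b)^\varepsilon\big)$ from \eqref{eq-major}. H\"older's inequality in $E$ finishes the proof, because $s(a)^{\varepsilon p'}=s(x)$ and $s(b)^{\varepsilon p'}=s(y)$.
\end{proof}

\section{The entropy minimization map and the heat flow}\label{sec-entropy}

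The entropy minimization map of \cite[Sec. 5]{CD} sends a state $\rho$ to the positive element $a$ of the unit ball that minimizes the quantum relative entropy $D(\rho\|a)$. Its inverse is described there as $a\mapsto J(a)a$, where $J$ is the duality map. We take this formula as our starting point and prove all that we need about it. The first lemma says that concavity makes the formula meaningful, and also produces a factorization through the Schatten $r$-norm.

\begin{lemma}\label{lem-factor}
Let $a$ be positive definite with $\n{a}_Y=1$. Then $\n{\cdot}_Y$ is differentiable at $a$, with derivative $z\mapsto\re\tr(J(a)z)$ for a positive definite $J(a)\in\cA$ that commutes with $a$. The matrix $G(a)=J(a)a$ is a state, and
\begin{equation}\label{eq-factor}
\n{az}_Y\le\|G(a)^{1/r}z\|_r\qquad(z\in\cA).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $a$ is diagonal, with entries $\alpha_j$. The function $u\mapsto\|u^{1/r}\|_{E^{(p)}}^r=\|u^{1/q}\|_E^q$ is concave and positively homogeneous on the positive cone. A supergradient $(\lambda_j)$ at the interior point $(\alpha_j^r)$ therefore satisfies
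\[
\n{u}_{E^{(p)}}^r\le\sum_j\lambda_j|u_j|^r\qquad(u\in\R^m),
\]
with equality at $u=(\alpha_j)$. In particular $\lambda_j>0$ for all $j$. Let $\rho$ and $w$ be the diagonal matrices with entries $\lambda_j\alpha_j^r$ and $\lambda_j^{-1/r}$. Then $\rho$ is a state, $a=w\rho^{1/r}$, and multiplication by $s(w)$ is a contraction from $\ell_r^m$ to $E^{(p)}$. By \eqref{eq-major},
\[
\n{z}_Y\le\n{w^{-1}z}_r\qquad(z\in\cA),
\]
with equality at $z=a$. The right side is differentiable at $a$, with derivative $z\mapsto\re\tr(\rho a^{-1}z)$. A convex function that is touched from above by a differentiable function is differentiable at the point of contact, with the same derivative. Hence $J(a)=\rho a^{-1}$ and $G(a)=\rho$. Replacing $z$ by $az$ gives \eqref{eq-factor}.
\end{proof}

The next result is a quantitative counterpart of \cite[Props. 5.6 and 5.7]{CD}. It is important that the constant in (a) does not depend on $p$. The passage from two matrices to a classical probability space is the device of Nussbaum and Szko{\l}a \cite{NS}.

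\begin{proposition}\label{prop-two-sided}
Let $a,b$ be positive definite with $\n{a}_Y=\n{b}_Y=1$, and put $h=\|G(a)^{1/2}-G(b)^{1/2}\|_2$. Then
\begin{enumerate}[(a)]
\item $\n{a-b}_Y\le Ch^{2/r}$ for a universal constant $C$;
\item $h^2\le(1+p'+r)\tr\big((J(a)-J(b))(a-b)\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose resolutions of the identity $(\Pi_j)$ and $(\Pi'_l)$ by rank one projections in $\cA$ such that
\[
a=\sum\alpha_j\Pi_j,\quad G(a)=\sum\rho_j\Pi_j,\quad b=\sum\beta_l\Pi_l',\quad G(b)=\sum\sigma_l\Pi_l'.
\]
The matrix $\omega_{jl}=\tr(\Pi_j\Pi'_l)$ is doubly stochastic. In setting (D) we use the coordinate projections, and $\omega$ is the identity. Give the pair $(j,l)$ probability $\rho_j\omega_{jl}$, and consider the random variables
\[
u=\Big(\frac{\beta_l}{\alpha_j}\Big)^{1/2},\qquad v=\Big(\frac{\sigma_l/\beta_l}{\rho_j/\alpha_j}\Big)^{1/2}.
\]
Then $\Ex u^2=\tr(J(a)b)\le1$ and $\Ex v^2=\tr(aJ(b))\le1$. Also $\Ex u^2v^2=1$ and $\Ex uv=1-h^2/2$. The trace in (b) equals $\eta=(1-\Ex u^2)+(1-\Ex v^2)\ge0$, and
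\begin{equation}\label{eq-h}
h^2=\Ex(uv-1)^2=\eta+\Ex(u-v)^2 .
\end{equation}

(a) Dividing $u^2-1=(uv-1)+u(u-v)$ by $u+1$ gives $|u-1|\le|uv-1|+|u-v|$. So $\Ex(u-1)^2\le4h^2$ by \eqref{eq-h}. Define
\[
\varphi(t)=\sqrt t\,e^{-(\log t)^2},\qquad U=\sum_{j,l}\varphi(\beta_l/\alpha_j)\,\Pi_j\Pi'_l .
\]
The function $\varphi(e^y)=e^{1/16}e^{-(y-1/4)^2}$ equals $\int e^{ity}\,d\gamma(t)$ for a complex measure $\gamma$ of total variation $e^{1/16}$. Hence $U=\int a^{-it}b^{it}\,d\gamma(t)$ and $\n{I-U}_\infty\le3$. The function $t\mapsto\varphi(t^2)$ is Lipschitz on $(0,\infty)$, say with constant $C_0$, and $\varphi(1)=1$. Therefore
\[
\|G(a)^{1/2}(I-U)\|_2^2=\Ex\big(1-\varphi(u^2)\big)^2\le4C_0^2h^2 .
\]
Now use \eqref{eq-factor}, and interpolate between the operator and Hilbert--Schmidt norms along the analytic family $\zeta\mapsto G(a)^{\zeta/2}(I-U)$:
\[
\n{a-aU}_Y\le\|G(a)^{1/r}(I-U)\|_r\le3^{1-2/r}(2C_0h)^{2/r}.
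\]
Interchanging $a$ and $b$ turns
\[
aU=\sum_{j,l}\sqrt{\alpha_j\beta_l}\,e^{-(\log\beta_l-\log\alpha_j)^2}\,\Pi_j\Pi_l'
\]
into its adjoint. Thus $\n{b-aU}_Y$ obeys the same bound, and (a) follows.

(b) We first claim that
\begin{equation}\label{eq-moments}
\Ex u^{2p}\le1,\qquad\Ex v^{2r'}\le1 .
\end{equation}
With $w_j=\alpha_j\rho_j^{-1/r}$, these two moments are
\[
\sum_{j,l}\omega_{jl}\,\rho_j\alpha_j^{-p}\beta_l^p\qquad\text{and}\qquad\sum_{j,l}\omega_{jl}\,(w_j\sigma_l/\beta_l)^{r'}.
\]
By Birkhoff's theorem and the symmetry of $E$ in setting (S), it suffices to bound the sums when $\omega$ is the identity. The gradient of $\n{\cdot}_{E^{(p)}}$ at $(\alpha_j)$ is $(\rho_j/\alpha_j)$. So $(\rho_j\alpha_j^{-p})$ is the gradient of $\n{\cdot}_E$ at $(\alpha_j^p)$, and it has norm one in $E^*$. As $\n{(\beta_l^p)}_E=1$, the first sum is at most $1$. By \eqref{eq-factor} and duality, multiplication by $(w_j)$ is a contraction from $(E^{(p)})^*$ to $\ell_{r'}^m$. Applying it to the unit vector $(\sigma_l/\beta_l)$ bounds the second sum.

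For $\kappa>1$ and $t>0$, the inequalities $t^{\kappa-1}\ge1+(\kappa-1)\log t$ and $\log t\ge2-2/\sqrt t$ give
\[
t^\kappa-1-\kappa(t-1)\ge(\kappa-1)(t\log t-t+1)\ge(\kappa-1)(\sqrt t-1)^2 .
\]
Together with \eqref{eq-moments}, this yields $\Ex(u-1)^2\le p'(1-\Ex u^2)$ and $\Ex(v-1)^2\le r(1-\Ex v^2)$. By the triangle and Cauchy--Schwarz inequalities, $\Ex(u-v)^2\le(p'+r)\eta$. Now (b) follows from \eqref{eq-h}.
\end{proof}

We pass from the sphere to the cone of positive definite matrices by homogeneity. Writing $\hat a=a/\n{a}_Y$, set
\[
\Phi(a)=\n{a}_Y^{r/2}\,G(\hat a)^{1/2},\qquad\Psi(a)=\n{a}_Y^{r-1}J(\hat a).
\]
Then $\Psi$ is the gradient of the convex function $\frac1r\n{\cdot}_Y^r$ on this cone, so both maps are continuous.

\begin{corollary}\label{cor-cone}
For all positive definite $a,b\in Y$,
\[
\n{a-b}_Y^r\lesssim\n{\Phi(a)-\Phi(b)}_2^2\lesssim p'\tr\big((\Psi(a)-\Psi(b))(a-b)\big).
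\]
\end{corollary}

\begin{proof}
Say $\alpha=\n{a}_Y\ge\beta=\n{b}_Y$, and let $h$ and $\eta$ be as in the last proof, for $\hat a$ and $\hat b$. Then
\[
\n{\Phi(a)-\Phi(b)}_2^2=(\alpha^{r/2}-\beta^{r/2})^2+(\alpha\beta)^{r/2}h^2\ge(\alpha-\beta)^r+\beta^rh^2 .
\]
Since $\n{a-b}_Y\le\alpha-\beta+\beta\|\hat a-\hat b\|_Y$ and $r\le3q/2$, the first inequality follows from Proposition \ref{prop-two-sided}(a). For the second, combine Proposition \ref{prop-two-sided}(b) with
\[
\n{\Phi(a)-\Phi(b)}_2\le\tfrac r2\alpha^{r/2-1}(\alpha-\beta)+\beta^{r/2}h
\]
and with the fact that the trace in the statement equals
\begin{multline*}
(\alpha^{r-1}-\beta^{r-1})(\alpha-\beta)+\alpha^{r-1}\beta\big(1-\tr(J(\hat a)\hat b)\big)+\beta^{r-1}\alpha\big(1-\tr(J(\hat b)\hat a)\big)\\
\ge\alpha^{r-2}(\alpha-\beta)^2+\beta^r\eta .\qedhere
\end{multline*}
\end{proof}

For scalars, the second inequality is the one behind the Stroock--Varopoulos estimate for Markov semigroups, and we use it in the same way. The outcome is that the increments of a smoothed $Y$-valued function are dominated, at \emph{every} pair of points, by those of a Hilbert-valued function of controlled energy.

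\begin{proposition}\label{prop-heat}
In the setting of Subsection \ref{sub-markov}, for every $F:V\to Y$ and $t>0$ there is $g:V\to H$ such that
\[
\n{Q_tF(x)-Q_tF(y)}_Y^r\le\n{g(x)-g(y)}^2\qquad(x,y\in V)
\]
and
\[
\cE(g)\lesssim\frac{p'}{t}\sum_x\mu(x)\n{F(x)}_Y^r .
\]
\end{proposition}

\begin{proof}
Assume $F\ne0$. Adding a small multiple of the identity to the positive and negative parts of $F$, write $F=F^+-F^-$ with $F^\pm(x)$ positive definite and $\sum_x\mu(x)\n{F^\pm(x)}_Y^r\le2\sum_x\mu(x)\n{F(x)}_Y^r$. The functions $F^\pm_\tau=P_\tau F^\pm$ also take positive definite values. By \eqref{eq-parts} and Corollary \ref{cor-cone},
\[
-\frac{d}{d\tau}\sum_x\mu(x)\frac{\n{F^\pm_\tau(x)}_Y^r}{r}=\sum_x\mu(x)\tr\big(\Psi(F^\pm_\tau(x))\,LF^\pm_\tau(x)\big)\gtrsim\frac{\cE(\Phi\circ F^\pm_\tau)}{p'} .
\]
Hence $\int_0^\infty\cE(\Phi\circ F_\tau^\pm)\,d\tau\lesssim p'\sum_x\mu(x)\n{F(x)}_Y^r$. Let $g(x)$ be the function $\tau\mapsto\big(\Phi(F_\tau^+(x)),\Phi(F_\tau^-(x))\big)$, viewed in the $L_2$ space of the probability measure $t^{-1}e^{-\tau/t}\,d\tau$, with the Hilbert--Schmidt norm on its values. Then $g$ satisfies the energy bound. By Jensen's inequality and Corollary \ref{cor-cone}, $\n{Q_tF(x)-Q_tF(y)}_Y^r\lesssim\n{g(x)-g(y)}^2$. It remains to multiply $g$ by a constant.
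\end{proof}

\section{Embeddings at a single scale}\label{sec-scale}

In this section distances between points of $X$ are written $\n{x-y}$, and we fix $\delta=10^{-6}$.

We begin with a form of the classical principle that entropy controls the speed of a reversible random walk \cite{Var,EK}. The adapted measure and the entropy dissipation in the proof also appear in the work of Gurel-Gurevich, Nachmias and Sachdeva on electrical flows \cite{GNS}.

\begin{lemma}\label{lem-speed}
Let $k\ge1$, and let $V\subset X$ be a finite set covered by at most $e^k$ balls of radius $\delta$. Suppose that the weights and the measure on $V$ satisfy $\sum_yc_{xy}\n{x-y}^2\le\mu(x)$ for all $x$. Put
\[
\Theta(t)=\sum_{x,y}\mu(x)Q_t(x,y)\n{x-y}^2 .
\]
Then $\Theta(t)\le6\delta^2+12kt$. Moreover, if $t_j=2^jt_0$ with $t_0>0$, then for every $N\ge1$
\[
\sum_{j=0}^N\frac{\Theta(t_j)}{t_j}\lesssim\frac{\delta^2}{t_0}+N+k .
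\]
\end{lemma}

\begin{proof}
Partition $V$ into at most $e^k$ nonempty sets $V_z$, each within distance $\delta$ of its center $z$. Let $h_z=P_t1_{V_z}$, so that $\sum_zh_z=1$, and let $\cI(t)=\sum_z\cE(\sqrt{h_z})$. The entropy $-\sum_{z,x}\mu(x)h_z(x)\log h_z(x)$ lies in $[0,k]$. By \eqref{eq-parts} and the inequality $(\alpha-\beta)(\log\alpha-\log\beta)\ge4(\sqrt\alpha-\sqrt\beta)^2$, its derivative in $t$ is at least $4\cI(t)$. Thus $\int_0^\infty\cI\le k/4$. For $\psi(t)=\int_0^t\sqrt{\cI}$, the Cauchy--Schwarz and Hardy inequalities give
\begin{equation}\label{eq-psi}
\psi(t)^2\le\frac{kt}4,\qquad\int_0^\infty\frac{\psi(t)^2}{t^2}\,dt\le k .
\end{equation}

Let $b(t)=\sum_{z,x}\mu(x)h_z(x)\n{x-z}^2$. Then $b(0)\le\delta^2$ and
\[
b'(t)=\sum_z\sum_{\{x,y\}}c_{xy}\big(h_z(x)-h_z(y)\big)\big(\n{y-z}^2-\n{x-z}^2\big).
\]
In each term name the two points so that $h_z(x)\ge h_z(y)$. The last factor is at most $2\n{x-z}\n{x-y}+\n{x-y}^2$, so the term is at most
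\[
4c_{xy}\sqrt{h_z(x)}\Big(\sqrt{h_z(x)}-\sqrt{h_z(y)}\Big)\n{x-z}\n{x-y}+c_{xy}h_z(x)\n{x-y}^2 .
\]
Summing, with Cauchy--Schwarz and the hypothesis on $\mu$, we get $b'\le4\sqrt{\cI b}+1$. So $b^*(t)=\max_{[0,t]}b$ satisfies $b^*\le\delta^2+t+4\psi\sqrt{b^*}$, whence $b\le2\delta^2+2t+16\psi^2$. By reversibility and the triangle inequality,
\[
\sum_{x,y}\mu(x)P_t(x,y)\n{x-y}^2\le2\delta^2+2b(t)\le6\delta^2+4t+32\psi(t)^2 .
\]
Averaging in time,
\[
\Theta(t)\le6\delta^2+4t+32\int_0^\infty\psi(\tau)^2e^{-\tau/t}\,\frac{d\tau}t .
\]
Both assertions now follow from \eqref{eq-psi}, since $\sum_jt_j^{-2}e^{-\tau/t_j}\lesssim\tau^{-2}$.
\end{proof}

The following proposition is where the two Mazur maps are combined.

\begin{proposition}\label{prop-local}
Let $k\ge3$ and $1\le R\le k$. Let $V\subset X$ be a finite set which lies in a ball of radius $R$ and is covered by at most $e^k$ balls of radius $\delta$. Then there is a map $\xi$ from $V$ to the unit sphere of $H$ with
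\[
\operatorname{Lip}(\xi)^2\lesssim R^{q-2}\,k\,(\log k)^q
\]
such that $\langle\xi(x),\xi(y)\rangle\le\frac34$ whenever $\n{x-y}\ge1$.
\end{proposition}

\begin{proof}
We may assume that the ball is centered at $0$. Call a pair $\{x,y\}$ \emph{far} if $\n{x-y}\ge1$; we may assume that there is one. We first prove an averaged statement. Fix positive weights with $\sum_{\{x,y\}}c_{xy}\n{x-y}^2=\frac14$, and a probability measure $\nu$ on the far pairs. Then
\[
\mu(x)=\sum_yc_{xy}\n{x-y}^2+\frac14\sum_y\nu(\{x,y\})
\]
is a probability measure to which Lemma \ref{lem-speed} applies.

Choose $p$ so that $p'=3\log k$, and let $f:V\to Y$ be the restriction of $T$. Since $R^{1/p'}\le2$, Lemmas \ref{lem-holder} and \ref{lem-lipschitz} give
\begin{equation}\label{eq-f}
\tfrac1{16}\n{x-y}\le\n{f(x)-f(y)}_Y\le4\n{x-y}^{1/p}.
\end{equation}
Let $t_j=2^j\delta^2/k$, and let $N$ be the first index with $t_N\ge k^2$, so that $N\lesssim\log k$. Put $F_j=f-Q_{t_j}f$. The identity $Q_t-Q_{2t}=Q_{2t}(I-Q_t)$ gives
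\begin{equation}\label{eq-bands}
f=F_0+\sum_{j=0}^{N-1}Q_{t_{j+1}}F_j+Q_{t_N}f .
\end{equation}
Apply Proposition \ref{prop-heat} to the $N+1$ terms after $F_0$, and call the resulting functions $g_0,\dots,g_N$. We have $\n{f(x)}_Y^r\le R^q$. By Jensen's inequality, \eqref{eq-f} and $r/p=q$,
\[
\sum_x\mu(x)\n{F_j(x)}_Y^r\le4^r\sum_{x,y}\mu(x)Q_{t_j}(x,y)\n{x-y}^q\lesssim R^{q-2}\Theta(t_j).
\]
Therefore Lemma \ref{lem-speed} yields
\begin{equation}\label{eq-energy}
\sum_{j=0}^N\cE(g_j)\lesssim p'\Big(R^{q-2}\sum_{j=0}^{N-1}\frac{\Theta(t_j)}{t_j}+\frac{R^q}{t_N}\Big)\lesssim R^{q-2}\,k\log k .
\end{equation}

The term $F_0$ is small at most points. Indeed, $\Theta(t_0)\le18\delta^2$ and $1/(2p)\ge\frac13$, so
\[
\sum_x\mu(x)\n{F_0(x)}_Y\le4\,\Theta(t_0)^{1/(2p)}\le4(18\delta^2)^{1/3}\le\tfrac1{512}.
\]
Thus the set where $\n{F_0}_Y>\frac1{64}$ has $\mu$-measure at most $\frac18$, and the far pairs that meet it have $\nu$-measure at most $\frac12$. For every other far pair, \eqref{eq-f}, \eqref{eq-bands} and H\"older's inequality give
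\[
\frac1{32}\le\sum_{j=0}^N\n{g_j(x)-g_j(y)}^{2/r}\le(N+1)^{1-1/r}\Big(\sum_{j=0}^N\n{g_j(x)-g_j(y)}^2\Big)^{1/r}.
\]
So $g=32^{r/2}(N+1)^{(r-1)/2}\bigoplus_jg_j$ satisfies $\n{g(x)-g(y)}\ge1$ on a set of far pairs of $\nu$-measure at least $\frac12$. Since $r-q\le q/(2\log k)$, we have $(N+1)^{r-1}\lesssim(\log k)^{q-1}$. By \eqref{eq-energy}, $\cE(g)\le B$ for a number $B\lesssim R^{q-2}k(\log k)^q$ which does not depend on the weights or on $\nu$.

Let $\mathcal K$ be the compact convex set of real positive semidefinite kernels on $V$ with ones on the diagonal. The Gaussian kernel $K(x,y)=\exp(-\n{g(x)-g(y)}^2)$ belongs to $\mathcal K$ and satisfies
\begin{equation}\label{eq-kernel}
\sum_{\{x,y\}}c_{xy}\big(1-K(x,y)\big)\le B,\qquad\int K\,d\nu\le\frac{1+e^{-1}}2\le\frac34 .
\end{equation}
Consider the following finitely many affine functions on $\mathcal K$:
\[
\frac{1-K(x,y)}{4\n{x-y}^2}-B\quad(x\ne y),\qquad K(x,y)-\frac34\quad(\{x,y\}\text{ far}).
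\]
The weights and $\nu$ were arbitrary. So \eqref{eq-kernel} shows that every combination of these functions with positive coefficients is nonpositive somewhere on $\mathcal K$, and by compactness the same holds for nonnegative coefficients. By the minimax theorem, one kernel $K\in\mathcal K$ makes all of them nonpositive. Writing $K(x,y)=\langle\xi(x),\xi(y)\rangle$ gives the required map, with $\operatorname{Lip}(\xi)^2\le8B$.
\end{proof}

Next we remove the bound on the diameter by a standard partition of unity. Its cost is $k/R$, and balancing this against Proposition \ref{prop-local} produces the exponent $1-1/q$.

\begin{proposition}\label{prop-scale}
Let $k\ge3$, and let $W,Z\subset X$ be finite sets such that every point of $W$ is within distance $\delta$ of $Z$. Suppose that each ball of radius $2k$ centered in $Z$ contains at most $e^k$ points of $Z$. Then there is a map $\xi$ from $W$ to the unit sphere of $H$ with $\operatorname{Lip}(\xi)\lesssim k^{1-1/q}\log k$ such that $\langle\xi(x),\xi(y)\rangle\le\frac34$ whenever $\n{x-y}\ge1$.
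\end{proposition}

\begin{proof}
Let $R=\max\{1,k^{1/q}/\log k\}$, and note that $2R+\delta\le2k$. For $z\in Z$, Proposition \ref{prop-local} gives a map $\xi_z$ on $\{x\in W:\n{x-z}\le R\}$. Since $R\lesssim k^{1/q}/\log k$, we have $\operatorname{Lip}(\xi_z)\lesssim k^{1-1/q}\log k$. For $x\in W$ define $u(x),\chi(x)\in\ell_2(Z)$ by
\[
u_z(x)=\big(e^{k(1-\n{x-z}/R)}-1\big)_+,\qquad\chi(x)=u(x)/\n{u(x)}.
\]
Observe that $\n{u(x)}\ge e^{k(1-\delta)}-1\ge e^{k/2}$. Suppose that $\tau=k\n{x-y}/R\le1$. Then $|u_z(x)-u_z(y)|\le2\tau(u_z(x)+1)$. The left side vanishes unless $\n{x-z}\le2R$, which happens for at most $e^k$ points $z$. Hence $\n{u(x)-u(y)}\le4\tau\n{u(x)}$ and $\n{\chi(x)-\chi(y)}\le8\tau$. The last inequality is trivial for $\tau>1$, so $\operatorname{Lip}(\chi)\le8k/R\le8k^{1-1/q}\log k$.

Set $\xi(x)=\bigoplus_z\chi_z(x)\xi_z(x)$, where a term is zero if $\chi_z(x)=0$. This is a unit vector, and the conclusion follows from
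\begin{align*}
\langle\xi(x),\xi(y)\rangle&=\sum_z\chi_z(x)\chi_z(y)\langle\xi_z(x),\xi_z(y)\rangle,\\
\n{\xi(x)-\xi(y)}^2&=\n{\chi(x)-\chi(y)}^2+\sum_z\chi_z(x)\chi_z(y)\n{\xi_z(x)-\xi_z(y)}^2 .\qedhere
\end{align*}
\end{proof}

\section{Finite sets with large distortion}\label{sec-lower}

Codes were used to construct metric spaces of large distortion by Khot and Naor \cite{KN}, and locally decodable codes were related to cotype by Bri\"et, Naor and Regev \cite{BNR}. Our examples come from the code generated by the lines of a finite affine space.

Fix $d\ge2$. Let $\F$ be the field with $2^l$ elements, let $\Omega=\F^d$, and let $M=|\Omega|$. We identify subsets of $\Omega$ with vectors in $\F_2^\Omega$. Let $\cC$ be the $\F_2$-span of the affine lines, and let $k=\dim\cC$. The first lemma is due to Guo, Kopparty and Sudan \cite{GKS}, and we include the short proof.

\begin{lemma}\label{lem-rank}
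As $l\to\infty$ we have $(k\log M)/M\to0$.
\end{lemma}

\begin{proof}
The rank of the point-line incidence matrix is the same over $\F_2$ and over $\F$. So the functions $\Omega\to\F$ that sum to zero on every line form a space of dimension $M-k$. Consider the $M$ linearly independent monomials $x_1^{e_1}\cdots x_d^{e_d}$ with $0\le e_j<2^l$. Suppose that for some $0\le b\le l-d$, the binary digits in positions $b,\dots,b+d-1$ vanish in all the $e_j$. We claim that the monomial sums to zero on every line.

Since the characteristic is $2$, its restriction to a parametrized line is a combination of powers $t^{f_1+\dots+f_d}$, where each binary digit of $f_j$ is at most that of $e_j$. Such a power sums to zero over $t\in\F$ unless $\sum f_j=a(2^l-1)$ for an integer $1\le a\le d$. In that case $2^{b+d}$ would divide $a+\sum f_j'$, where $f_j'<2^b$ is the residue of $f_j$ modulo $2^{b+d}$. This is impossible, as $1\le a+\sum f_j'\le d2^b<2^{b+d}$.

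Using $\lfloor l/d\rfloor$ disjoint blocks of digits, we get $k/M\le(1-2^{-d^2})^{\lfloor l/d\rfloor}$, while $\log M=dl\log2$.
\end{proof}

The second lemma follows the sampling method of Karger \cite{Kar}, which was extended to codes in \cite{KPS}. Here translation invariance makes the counting easy.

\begin{lemma}\label{lem-split}
For large $l$ there is a partition $\Omega=A\cup B$ such that $\frac14|S|\le|S\cap A|\le\frac34|S|$ for all $S\in\cC$.
\end{lemma}

\begin{proof}
Choose $\Omega_0\subset\Omega$ with $k$ elements such that $S\mapsto S\cap\Omega_0$ is injective on $\cC$. Every translate of $\Omega_0$ has the same property. A nonempty $S\in\cC$ with $w$ elements meets every translate, and on average it does so in $wk/M$ points. Hence $w\ge M/k$, and $S$ is determined by a translate together with at most $wk/M$ of its points. The number of such $S$ is therefore at most $M(k+1)^{wk/M}\le M^{2wk/M}$. For large $l$ this is at most $e^{w/16}$, by Lemma \ref{lem-rank}.

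Let $A$ be a uniformly random subset of $\Omega$. By Hoeffding's inequality, the conclusion fails for a given $S$ with probability at most $2e^{-|S|/8}$. The total probability of failure is at most $\sum_{w\ge M/k}2e^{-w/16}$, which tends to $0$.
\end{proof}

\begin{proposition}\label{prop-lower}
Let $2\le q<\infty$ and $\varepsilon>0$. For all large $n$, some finite-dimensional space $\ell_q^a(\ell_1^b)$ has a subset with at most $n$ points whose Euclidean distortion is at least $(\log n)^{1-1/q-\varepsilon}$.
\end{proposition}

\begin{proof}
Take $d>1/\varepsilon$, and let $l$ be the largest integer for which $2^M\le n$, so that $M\ge2^{-d}\log n$. Let $A,B$ be as in Lemma \ref{lem-split}. Since $\Omega$ is a disjoint union of lines, it belongs to $\cC$, and so $|A|\le3|B|$.

For $u\in\Omega$, let $\gamma_u$ be the $\F_2$-valued function on the set of lines which equals $1$ exactly on the lines through $u$. Let $\Gamma$ be the additive group generated by these functions; it has at most $2^M$ elements. Every character of $\Gamma$ is given by the parity of a sum over some family of lines. Consequently, for each character $\chi$ the set $S_\chi=\{u:\chi(\gamma_u)=-1\}$ belongs to $\cC$, and $|S_\chi\cap B|\le3|S_\chi\cap A|$. For $g:\Gamma\to H$ and uniformly random $\gamma\in\Gamma$, Parseval's identity gives
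\begin{multline}\label{eq-poincare}
\sum_{u\in B}\Ex\n{g(\gamma+\gamma_u)-g(\gamma)}^2=4\sum_\chi|S_\chi\cap B|\,\n{\hat g(\chi)}^2\\
\le3\sum_{u\in A}\Ex\n{g(\gamma+\gamma_u)-g(\gamma)}^2 .
\end{multline}

Each point lies on $b=(M-1)/(2^l-1)\ge M^{1-1/d}$ lines. Define $f:\Gamma\to\ell_q^{|B|}(\ell_1^b)$ as follows: the block of $f(\gamma)$ indexed by $v\in B$ lists the values of $\gamma$, read as real numbers $0$ or $1$, on the lines through $v$. Adding $\gamma_u$ to $\gamma$ changes exactly one entry of this block if $u\ne v$, and all $b$ entries if $u=v$. Therefore $\n{f(\gamma+\gamma_u)-f(\gamma)}$ equals $|B|^{1/q}$ for $u\in A$, and it is at least $b$ for $u\in B$.

If $\phi:f(\Gamma)\to H$ is noncontracting and $D$-Lipschitz, then \eqref{eq-poincare} for $g=\phi\circ f$ gives $|B|b^2\le3|A|D^2M^{2/q}$. Thus $D\ge\frac13M^{1-1/q-1/d}$, which suffices for large $n$.
\end{proof}

To move these examples into an ideal, we use a variant of Davis's interpolation construction of symmetric spaces \cite{Dav}.

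\begin{lemma}\label{lem-symmetric}
For $2\le q<\infty$ there is a $1$-symmetric sequence space $E$ with $M_{(q)}(E)=1$ that contains a $3$-isomorphic copy of every $\ell_q^a(\ell_1^b)$.
\end{lemma}

\begin{proof}
Let $n_1=1$ and $n_{j+1}=16j^2n_j$. For finitely supported $x$ put
\[
\n{x}_{(j)}=\inf_{x=y+z}\big(n_j^{-1/4}\n{y}_1+\sqrt j\,n_j^{1/4}\n{z}_2\big),\qquad\n{x}_E=\Big(\sum_j\n{x}_{(j)}^q\Big)^{1/q},
\]
and let $E$ be the completion. The dual of $\n{\cdot}_{(j)}$ is the maximum of multiples of the $\ell_\infty$ and $\ell_2$ norms, so it is $q'$-convex with constant $1$. Hence $\n{\cdot}_{(j)}$ is $q$-concave with constant $1$ \cite[Prop. 1.d.4]{LT}, and so is $\n{\cdot}_E$.

Take disjoint sets $A_{j,1},\dots,A_{j,j}$ of size $n_j$, disjoint also for different $j$. For $a_j\in\ell_1^j$ let $x_j=n_j^{-3/4}\sum_ta_j(t)1_{A_{j,t}}$. The multiple $n_j^{-1/4}\operatorname{sign}(x_j)$ has norm at most $1$ in the dual of $\n{\cdot}_{(j)}$, and testing against it gives $\n{x_j}_{(j)}\ge\n{a_j}_1$. On the other hand,
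\[
\n{x_i}_{(j)}\le\min\big\{(n_i/n_j)^{1/4},\sqrt j\,(n_j/n_i)^{1/4}\big\}\n{a_i}_1\le2^{-|i-j|}\n{a_i}_1 .
\]
By unconditionality and Young's inequality, the norm in $E$ of a finite sum $\sum x_j$ is between $1$ and $3$ times $(\sum\n{a_j}_1^q)^{1/q}$.
\end{proof}

\section{The main result}\label{sec-main}

It remains to put the scales together. We do this by sorting the points according to the local growth of balls, an idea that comes from measured descent \cite{KLMN} and from the gluing theorem of \cite{ALN}.

\begin{theorem}\label{thm-main}
Let $2\le q<\infty$. Let $X$ be a $q$-concave Banach lattice, or let $X=S_E$ for a $q$-concave $1$-symmetric sequence space $E$, and let $M_{(q)}$ be the concavity constant. Then for all $n\ge16$,
\[
c_2^n(X)\le C_q\,M_{(q)}\,(\log n)^{1-1/q}(\log\log n)^2,
\]
where $C_q$ depends only on $q$. The exponent is optimal: we have $c_2^n(X)=(\log n)^{1-1/q+o(1)}$ for the lattice $X=\ell_q(\ell_1)$, and also for $X=S_E$ with a suitable $q$-concave $E$.
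\end{theorem}

\begin{proof}
The lower bounds follow from Proposition \ref{prop-lower} and Lemma \ref{lem-symmetric}, since $S_E$ contains $E$.

For the upper bound we renorm so that $M_{(q)}=1$, and reduce to the settings of Section \ref{sec-preliminaries}. Finite matrices are dense in $S_E$ \cite[Prop. 2.1]{CD}, and the real-linear map
$x\mapsto\left(\begin{smallmatrix}0&x\\x^*&0\end{smallmatrix}\right)$
has distortion at most $2$. This leads to setting (S). A $q$-concave lattice is order continuous, so each of its finite subsets can be approximated within the span of finitely many disjoint positive vectors \cite[Sec. 1.b]{LT}. This leads to setting (D). We may therefore assume that $X$ is as in Section \ref{sec-scale}.

Let $\mathcal M\subset X$ have $n$ points, and let $B(x,t)$ denote balls in $\mathcal M$. Put $\Lambda=33\log n$. For $i\in\mathbb Z$ and $k\in\{4,8,16,\dots\}$ define
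\[
\kappa_i(x)=\log\frac{|B(x,\Lambda2^i)|}{|B(x,\delta2^i/4)|},\qquad S_{i,k}=\Big\{x\in\mathcal M:\frac k8<\kappa_i(x)\le\frac k4\Big\}.
\]
We consider only the pairs $(i,k)$ with $S_{i,k}\ne\emptyset$. For these $k<8\log n$, so $4k+1\le\Lambda$. Let $W_{i,k}$ be the set of points of $\mathcal M$ within distance $\delta2^i/8$ of $S_{i,k}$.

Let $Z$ be a maximal subset of $S_{i,k}$ whose mutual distances exceed $\delta2^i/2$. Every point of $W_{i,k}$ is within distance $\delta2^i$ of $Z$. Suppose that $Z'\subset Z$ lies in a ball of radius $2k2^i$. The sets $B(z,\delta2^i/4)$ with $z\in Z'$ are disjoint. If the one of least cardinality has center $z_0$, then all of them lie in $B(z_0,\Lambda2^i)$, and hence $|Z'|\le e^{\kappa_i(z_0)}\le e^k$. After rescaling, Proposition \ref{prop-scale} provides unit vectors $\xi_{i,k}(x)$, for $x\in W_{i,k}$, with
\[
\operatorname{Lip}(\xi_{i,k})\lesssim2^{-i}k^{1-1/q}\log k
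\]
and with $\langle\xi_{i,k}(x),\xi_{i,k}(y)\rangle\le\frac34$ whenever $\n{x-y}\ge2^i$. Set
\[
g_{i,k}(x)=\big(\delta2^i/8-\dist(x,S_{i,k})\big)_+\,\xi_{i,k}(x),
\]
understood to be $0$ outside $W_{i,k}$. Then $\operatorname{Lip}(g_{i,k})\lesssim k^{1-1/q}\log k$ on $\mathcal M$. The embedding is $g=\bigoplus_{i,k}g_{i,k}$.

We first bound its expansion. If $x\in W_{i,k}$, comparing with a nearest point of $S_{i,k}$ shows that
\[
\log\frac{|B(x,2\Lambda2^i)|}{|B(x,\delta2^i/8)|}>\frac k8 .
\]
By telescoping, the sum of the left side over all $i\in\mathbb Z$ is at most $\lceil\log_2(16\Lambda/\delta)\rceil\log n$. So for fixed $x$ and $k$, the number of $i$ with $g_{i,k}(x)\ne0$ is $\lesssim k^{-1}\log n\log\log n$. There are $\lesssim\log\log n$ values of $k$, and $q\ge2$, so
\[
\operatorname{Lip}(g)^2\lesssim\log n\,\log\log n\sum_kk^{1-2/q}(\log k)^2\lesssim(\log n)^{2-2/q}(\log\log n)^4 .
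\]

To bound the contraction, let $2^i\le\n{x-y}<2^{i+1}$. The balls of radius $\delta2^i/4$ about $x$ and $y$ are disjoint, and we may assume that the one about $x$ has no more points than the other. Both lie in $B(x,\Lambda2^i)$, so $\kappa_i(x)\ge\log2>\frac12$. Hence $x\in S_{i,k}$ for some $k$. Whether or not $y\in W_{i,k}$,
\[
\n{g(x)-g(y)}\ge\langle g_{i,k}(x)-g_{i,k}(y),\xi_{i,k}(x)\rangle\ge\frac14\cdot\frac{\delta2^i}8\ge\frac{\delta}{64}\n{x-y}.\qedhere
\]
\end{proof}

The space $\ell_1$ is $2$-concave with constant $1$, and the cube $\{0,1\}^m\subset\ell_1\subset S_1$ has Euclidean distortion $\sqrt m$ \cite{Enf}. This gives the result for the trace class.

\begin{corollary}\label{cor-trace}
There are universal constants $c,C>0$ such that for all $n\ge16$,
\[
c\sqrt{\log n}\le c_2^n(S_1)\le C\sqrt{\log n}\,(\log\log n)^2 .
\]
\end{corollary}

We can now answer the question from the introduction.

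\begin{theorem}\label{thm-characterization}
Let $X$ be a Banach lattice or a unitarily invariant ideal. The following conditions are equivalent.
\begin{enumerate}[(a)]
\item $c_2^n(X)=o(\log n)$.
\item $c_2^n(X)=O((\log n)^\alpha)$ for some $\alpha<1$.
\item $X$ does not contain $\ell_\infty^m$'s uniformly, that is, $X$ has finite cotype.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (b) implies (a). Every $n$-point metric space is isometric to a subset of $\ell_\infty^n$, and expanders have Euclidean distortion of order $\log n$ \cite{LLR,AR}. So (a) implies (c). If (c) holds, then the lattice $X$, or the subspace $E$ of $X=S_E$, is $q$-concave for some $2\le q<\infty$. Theorem \ref{thm-main} then gives (b).
\end{proof}

\begin{remark}
By \cite[Thm. 6.4]{CD}, an ideal $S_E$ satisfies these conditions exactly when its unit sphere is uniformly homeomorphic to a Hilbert sphere.
\end{remark}

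\begin{remark}
The exponent in Theorem \ref{thm-main} describes the worst space with a given concavity, and individual spaces can do better, as $L_q$ does for $q>2$ \cite{NR}. We do not know whether the factor $(\log\log n)^2$ can be removed from Corollary \ref{cor-trace}, as is the case for $L_1$ \cite{CNR}.
\end{remark}

\end{document}
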